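\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,stmaryrd}

\newcommand{\bfrak}{\mathfrak b}
\newcommand{\cfrak}{\mathfrak c}
\newcommand{\dfrak}{\mathfrak d}
\newcommand{\SN}{\mathcal{SN}}
\newcommand{\MA}{\mathcal{MA}}
\newcommand{\NA}{\mathcal{NA}}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Sc}{\mathcal S}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Aor}{\mathbb A}
\newcommand{\Bor}{\mathbb B}
\newcommand{\sE}{\mathsf E}
\newcommand{\sG}{\mathsf G}
\newcommand{\sR}{\mathsf R}
\newcommand{\sK}{\mathsf K}
\newcommand{\sP}{\mathsf P}
\newcommand{\sV}{\mathsf V}
\newcommand{\sW}{\mathsf W}
\newcommand{\Ch}{\mathsf{Ch}}
\newcommand{\rs}{{\upharpoonright}}
\newcommand{\inU}[1]{\llbracket #1\in U\rrbracket}
\DeclareMathOperator{\last}{last}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\Esc}{Esc}
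\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\non}{non}
\DeclareMathOperator{\cov}{cov}
\setlist[enumerate]{label=\rm(\arabic*)}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{problem}[equation]{Problem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}

\title{The Borel conjecture is consistent with $\bfrak<\dfrak$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Borel conjecture is consistent with $\bfrak<\dfrak$. More precisely, assume CH, let $\aleph_2\le\kappa\le\lambda$ be regular and let $\mu=\mu^{\aleph_0}\ge\lambda$. Then there is a cofinality preserving extension where $\bfrak=\kappa$, $\dfrak=\lambda$, $\cfrak=\mu$, and all strong measure zero sets, hence all meager-additive and null-additive sets, are countable. Thus, for regular $\dfrak$, Rothberger's inequality $\bfrak>\aleph_1$ is the only restriction that the conjecture places on these three cardinals. The proof introduces a two-dimensional ccc system of Laver forcings with ultrafilters, which adds two mutually unbounded towers.
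\end{abstract}
\maketitle

\section{Introduction and Preliminaries}

This paper deals with the extreme case in the theory of the null-additive, meager-additive and strong measure zero ideals, namely the case in which all three consist of the countable sets. Our goal is to find out what this case implies about the order of eventual domination. We first fix some notation.

\begin{notation}\
\begin{enumerate}
\item $\mathcal N$ and $\mathcal M$ are the ideals of null and of meager subsets of $2^\omega$, and $\cfrak:=2^{\aleph_0}$.
\item A star, as in $\le^*$, $\subseteq^*$ and $=^*$, allows finitely many exceptions. The cardinals $\bfrak$ and $\dfrak$ are the least sizes of an unbounded and of a cofinal subset of $\langle\omega^\omega,\le^*\rangle$.
\item Let $e\subseteq\omega$ be infinite. It \emph{decides} $X\subseteq\omega$ if $e\subseteq^*X$ or $e\subseteq^*\omega\smallsetminus X$. For $f\in\omega^\omega$, it is \emph{$f$-sparse} if $f(m)<n$ whenever $m<n$ are in $e$ and $m$ is large enough. When $e$ is compared with a function, we mean its increasing enumeration.
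\end{enumerate}
\end{notation}

\begin{definition}
A set $X\subseteq2^\omega$ has \emph{strong measure zero} if, for every infinite $e\subseteq\omega$, there are $\sigma_n\in2^n$ ($n\in e$) such that each $x\in X$ extends infinitely many $\sigma_n$. It is \emph{meager-additive} if $X+A\in\mathcal M$ for all $A\in\mathcal M$, and \emph{null-additive} if $X+A\in\mathcal N$ for all $A\in\mathcal N$. The corresponding ideals are $\SN$, $\MA$ and $\NA$. The \emph{Borel conjecture} (BC) says that every member of $\SN$ is countable.
\end{definition}

By theorems of Shelah and of Galvin, Mycielski and Solovay, $\NA\subseteq\MA\subseteq\SN$ (see~\cite{BJ}). The cardinal characteristics of the first two ideals, and their position relative to $\bfrak$, have been studied by Cardona, Mej\'ia and Rivera-Madrid~\cite{CMR,CMR2}. Under BC the three ideals coincide and have uniformity $\aleph_1$. There is also a classical consequence for $\bfrak$.

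\begin{theorem}[Rothberger~\cite{Ro}]\label{roth}
BC implies $\bfrak\ge\aleph_2$.
\end{theorem}

Laver~\cite{La} proved the consistency of BC by a countable support iteration, so $\cfrak=\aleph_2$ in his model. The same value holds in the model of Goldstern, Kellner, Shelah and Wohofsky~\cite{GKSW} for BC together with the dual Borel conjecture. The continuum can be made larger.

\begin{theorem}[Judah, Shelah and Woodin~\cite{JSW}]
BC is consistent with arbitrarily large continuum.
\end{theorem}

That model is obtained by adding random reals, which changes neither $\bfrak$ nor $\dfrak$. So $\bfrak=\dfrak=\aleph_2$ in all these models. Without BC, Hechler's theorem~\cite{He} gives $\bfrak$ and $\dfrak$ any reasonable pair of values. This leads to the following question.

\begin{problem}\label{prob}
Does BC imply $\bfrak=\dfrak$, that is, the existence of a scale?
\end{problem}

The usual methods do not apply. By Theorem~\ref{roth}, a counterexample needs $\cfrak\ge\aleph_3$, which excludes countable support iterations (see~\cite{Br17} for a discussion of problems of this kind). It also needs $\non(\MA)<\bfrak$, and it is observed in~\cite[Sec.~2]{CMR} that finite support iterations cannot force this, because of the Cohen reals that they add. Hechler's non-linear iteration adds Cohen reals as well.

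We answer Problem~\ref{prob} in the negative.

\begin{main}\label{A}
Assume CH. Let $\aleph_2\le\kappa\le\lambda$ be regular cardinals and let $\mu=\mu^{\aleph_0}\ge\lambda$. Then there is a cofinality preserving poset forcing BC and
\[\bfrak=\kappa,\qquad\dfrak=\lambda,\qquad\cfrak=\mu.\]
In particular, BC is consistent with $\bfrak<\dfrak<\cfrak$.
\end{main}

Starting from GCH, this realizes every triple of values allowed by ZFC and Theorem~\ref{roth} in which $\dfrak$ is regular. We also get more precise information about the model.

\begin{main}\label{B}
The poset of Theorem~\ref{A} is a $\sigma$-closed $\aleph_2$-cc poset followed by a ccc poset. It forces that $\langle\omega^\omega,\le^*\rangle$ is Tukey equivalent to $\kappa\times\lambda$, and that some selective ultrafilter has a $\subseteq^*$-decreasing base indexed by $\kappa\times\lambda$.
\end{main}

We now describe the method. We add a matrix of infinite sets $e_{\alpha,\beta}\subseteq\omega$ which is $\subseteq^*$-decreasing in both directions. Between two consecutive points of $e_{1,1}$ there is first a long stretch where $e_{0,1}$ has many points and $e_{1,0}$ has none, and then a long stretch where the roles are reversed. This pattern is repeated, in a nested way, at all positions of the matrix. It makes each column unbounded over the previous columns and each row unbounded over the previous rows.

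The result is not an iteration in the usual sense in either direction. Each countable rectangle of the matrix carries its own Laver forcing with ultrafilters, and we prove that these forcings project onto each other (Theorem~\ref{proj}). The word ``long'' is measured by selective ultrafilters of the intermediate models, and selectivity is what preserves the failure of strong measure zero (Theorem~\ref{allsafe}). These ultrafilters must cohere over all rectangles. We achieve this through Lemma~\ref{unsplit}, which shows that any set of integers added by a rectangle is decided by a set computed from the single real at its corner.

Several ingredients come from earlier work. Laver forcing with a system of ultrafilters, and the use of a $\sigma$-closed preparation followed by a ccc poset to force BC, are found in~\cite{GKSW}. Lemma~\ref{base} adapts Laver's argument~\cite{La} that his generic real destroys strong measure zero. Lemma~\ref{sparse} is related to Brendle's theorem~\cite{Br95} that one Laver real makes $\dfrak=\aleph_1$. The ccc comes from a coherent Suslin forest, a notion that goes back to Jech~\cite{Je} and was developed by Eskew~\cite{Es}.

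Section~\ref{zfc} contains the combinatorial tools. The matrix is built in Section~\ref{matrix}, the preservation theorem is proved in Section~\ref{pres}, and Theorems~\ref{A} and~\ref{B} are proved in Section~\ref{cons}.

\section{ZFC results}\label{zfc}

We first develop the Laver forcings that we use, in terms of two-valued measures on Borel sets. We then prove two thinning lemmas, and finish with a fact about countable sets of ordinals.

\begin{notation}
All ultrafilters are on countable sets and may be principal. We say that \emph{$\sW$-most} $i$ have a property if the set of such $i$ is in $\sW$. Given ultrafilters $\sV_i$ on a common set, put
\[\lim_{i\to\sW}\sV_i:=\{Y\mid Y\in\sV_i\text{ for $\sW$-most }i\}.\]
We write $p\cup\sV$ for the image of $\sV$ under $s\mapsto p\cup s$, and we use similar notation for other maps.
\end{notation}

Fix a countable set $N$ and an element $a\in N$. Let $X_N$ be the Polish space $\mathcal P(\omega\times N)$. For $z\in X_N$ and $b\in N$, put $z(b):=\{n\mid(n,b)\in z\}$. A \emph{stem} is a $u\in X_N$ with all $u(b)$ finite. A \emph{segment} is a non-empty finite $s\in X_N$. The first coordinates of its elements are its \emph{times}, and $\last(s)$ is the largest one. We say that $s$ is \emph{above} $\varphi\colon N\to\omega$ if $n>\varphi(b)$ for all $(n,b)\in s$. For a stem $u$, put
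\[z^u_n:=\{(m,b)\in z\smallsetminus u\mid m\le n\}.\]

\begin{definition}\label{system}
An ultrafilter on the segments is \emph{regular} if most $s$ satisfy $s(a)=\{\last(s)\}$ and, for each $\varphi$, most $s$ are above $\varphi$. A \emph{system} consists of a non-empty countable set $\Sc$ of stems, closed under unions with segments, and of a regular ultrafilter $\sE_u$ for each $u\in\Sc$. A \emph{start} is a pair $(u,\sE)$ with $u\in\Sc$ and $\sE$ regular. We write $u$ for the start $(u,\sE_u)$.

A \emph{tree at $(u,\sE)$} is a set $T$ of finite sequences of segments, closed under initial segments, such that $\{s\mid\langle s\rangle\in T\}\in\sE$ and such that the following hold for each $\langle s_0,\dots,s_k\rangle\in T$, where $t_k:=s_0\cup\dots\cup s_k$.
\begin{enumerate}[label=\rm(\roman*)]
\item $\{s\mid\langle s_0,\dots,s_k,s\rangle\in T\}\in\sE_{u\cup t_k}$.
\item $s_k(a)=\{\last(s_k)\}$. The times of $s_k$ exceed those of $s_0,\dots,s_{k-1}$ and the elements of $u(a)$. If $(n,b)\in s_k$, then $n$ exceeds the elements of $u(b)$.
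\end{enumerate}
Let $[T]$ be the set of the points $z=u\cup\bigcup_ks_k$ given by the branches of $T$.
\end{definition}

By regularity, (ii) can always be arranged by shrinking, and we do so without mention. It ensures that $z(a)=u(a)\cup\{\last(t_k)\mid k<\omega\}$ and that $z^u_n=t_k$ for $n=\last(t_k)$. We keep the notation $t_k$ throughout.

Fix a system. For a Borel set $B\subseteq X_N$, let $\nu_{u,\sE}(B):=1$ if $[T]\subseteq B$ for some tree $T$ at $(u,\sE)$, and $\nu_{u,\sE}(B):=0$ otherwise. Call $B$ \emph{null} if $\nu_u(B)=0$ for all $u\in\Sc$. \emph{Almost surely} means outside a null set. The first item below is a well-known form of the Galvin--Prikry theorem.

\begin{lemma}\label{nu}
Let $(u,\sE)$ be a start.
\begin{enumerate}
\item $\nu_{u,\sE}$ is a two-valued finitely additive probability measure on the Borel sets.
\item\label{harm} $\nu_{u,\sE}(B)=\nu_{u\cup s}(B)$ for $\sE$-most $s$.
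\item\label{read} For each segment $t$, let $\mathcal B_t$ be a finite family of Borel sets. Then there is a tree at $(u,\sE)$ such that, along each branch, for all $k$ and all $B\in\mathcal B_{t_k}$,
\[z\in B\iff\nu_{u\cup t_k}(B)=1.\]
\item The null sets form a $\sigma$-ideal, and $\nu_{u,\sE}$ vanishes on it.
\end{enumerate}
\end{lemma}
\begin{proof}
(1): Trees have branches, and the intersection of two trees at the same start is a tree. So it is enough to show that $B$ or its complement has value $1$. Consider the game where I plays a set in the current ultrafilter, II picks a segment from it, and I wins if the resulting point is in $B$. It is determined, by Borel determinacy~\cite[Thm.~20.5]{Ke}. A winning strategy for I gives a tree with $[T]\subseteq B$. Given a winning strategy for II, the set of its possible answers at any position meets every set in the current ultrafilter, so it belongs to the ultrafilter. By choosing one move of I for each answer, we get a tree with $[T]\cap B=\emptyset$.

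(2): The part of a tree above $\langle s\rangle$ is a tree at $u\cup s$.

(3): Choose a tree $T_t$ at $u\cup t$ such that $[T_t]$ is contained in, or disjoint from, each member of $\mathcal B_t$. Require, for each $k$, that the continuation after $s_k$ stays in $T_{t_k}$. Each node receives finitely many requirements.

(4): Given null sets $B_j$, apply (3) to $\mathcal B_t:=\{B_j\mid j\le\last(t)\}$.
\end{proof}

We refer to Lemma~\ref{nu}\ref{read} as \emph{reading}. The next poset consists of rules for selecting a subset of an infinite set.

\begin{definition}
For a family $A$ of non-empty finite subsets of $\omega$ and for $e\subseteq\omega$, put $e^A:=\{n\in e\mid e\cap[0,n]\in A\}$. Let $\Aor$ be the set of those $A$ such that $e^A$ is infinite for all infinite $e$. Put $A'\le A$ if $e^{A'}\subseteq^*e^A$ for all infinite $e$.
\end{definition}

The poset $\Aor$ is $\sigma$-closed. Indeed, given $A_0\ge A_1\ge\cdots$, define a lower bound $A$ recursively: $r\in A$ iff $r\in A_0\cap\dots\cap A_m$, where $m$ is the number of proper initial segments of $r$ in $A$.

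For the next two proofs, fix an injection $\varphi\colon N\to\omega$. Only finitely many segments above $\varphi$ have a given last time.

\begin{lemma}\label{sparse}
Let $u\in\Sc$, $A\in\Aor$, and let $f\colon X_N\to\omega^\omega$ be Borel. Then there is some $A'\subseteq A$ in $\Aor$ such that $\nu_u(z(a)^{A'}\text{ is $f(z)$-sparse})=1$.
\end{lemma}
\begin{proof}
Take a tree $T$ at $u$ with all segments above $\varphi$, which reads at each $t$ the sets $\{z\mid f(z)(j)<\last(t)\}$ for $j\le\last(t)$. A node $\langle s_0,\dots,s_k\rangle$ lies \emph{over} $r$ if $(u\cup t_k)(a)=r$. It \emph{settles} $j$ if, for some $i\le k$, we have $j\le\last(t_i)$ and $\nu_{u\cup t_i}(f(z)(j)<\last(t_i))=1$. By reading, each branch has a node that settles $j$. Say that $r$ \emph{secures} $j$ if all nodes over $r$ settle $j$. There are finitely many nodes over each $r$. So, by K\"onig's lemma, all long enough initial segments of any infinite set secure $j$.

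Define recursively: $r\in A'$ iff $r\in A$ and $r$ secures $\max r'$ for each proper initial segment $r'\in A'$ of $r$. Then $A'\in\Aor$. If $z\in[T]$ and $j<n$ are in $z(a)^{A'}\smallsetminus u(a)$, then the node of $z$ over $z(a)\cap[0,n]$ settles $j$. Hence $f(z)(j)<n$.
\end{proof}

The point of the following lemma is that $X$ depends on all of $z$, while $z(a)^{A'}$ depends only on $z(a)$.

\begin{lemma}\label{unsplit}
Let $u\in\Sc$, $A\in\Aor$, and let $X\colon X_N\to\mathcal P(\omega)$ be Borel. Then there is some $A'\subseteq A$ in $\Aor$ such that $\nu_u(z(a)^{A'}\text{ decides }X(z))=1$.
\end{lemma}
\begin{proof}
Let $r$ range over the non-empty finite subsets of $\omega$. The \emph{successors} of $r$ are the sets $r\cup\{m\}$ with $m>\max r$. An \emph{$r$-vector} is a function into $2$ on the set of segments $t$ above $\varphi$ with $\last(t)=\max r$. There are finitely many $r$-vectors. One of them is
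\[x_r(t):=\nu_{u\cup t}(\max r\in X(z)).\]
Given an $(r\cup\{m\})$-vector $v_m$ for each $m>\max r$, their \emph{limit} is the $r$-vector $v$ such that, for each $t$,
\[v(t)=v_{\last(s)}(t\cup s)\text{ for $\sE_{u\cup t}$-most }s.\]

Let $\langle K(r)\rangle_r$ be the least family of sets of vectors that is closed under limits and has $x_r\in K(r)$ for $r\in A$. Each member of $K(r)$ has an ordinal rank. Rank $0$ means that $r\in A$ and the vector is $x_r$, and any other member is a limit of vectors of smaller rank. If $K(r)$ were empty, then $r\notin A$ and $K(r')$ would be empty for some successor $r'$. Iterating this would contradict $A\in\Aor$. So all $K(r)$ are non-empty.

Put $K^0:=K$, let $K^{\zeta+1}(r)$ be the set of limits of vectors chosen from the sets $K^\zeta(r\cup\{m\})$, and take intersections at limit ordinals. Since $K^1(r)\subseteq K^0(r)$, these sets decrease. They remain non-empty, at limit ordinals because they are finite. So they stabilize at a family $K^\infty$ of non-empty sets in which each vector is a limit of vectors of $K^\infty$. Choose recursively $v_r\in K^\infty(r)$ such that $v_r$ is the limit of the $v_{r\cup\{m\}}$.

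We now define $w_r\in K(r)$ and $A'$ by recursion. If $r$ is a singleton or a successor of a member of $A'$, put $w_r:=v_r$. If $w_r$ has rank $0$, put $r$ into $A'$. Otherwise, choose vectors $w_{r\cup\{m\}}$ of smaller rank whose limit is $w_r$. Clearly $A'\subseteq A$, and $A'\in\Aor$ because ranks cannot decrease forever.

By the definition of limit and by reading, there is a tree at $u$, with all segments above $\varphi$, such that the following hold along each branch, where $r_k:=(u\cup t_k)(a)$.
\begin{itemize}
\item $v_{r_k}(t_k)=v_{r_{k+1}}(t_{k+1})$. Call this common value $i$.
\item If $r_k\notin A'$, then $w_{r_k}(t_k)=w_{r_{k+1}}(t_{k+1})$.
\item $x_{r_k}(t_k)=1$ iff $\max r_k\in X(z)$.
\end{itemize}
If $k<l$ are consecutive indices with $r_k,r_l\in A'$, then
\[i=v_{r_{k+1}}(t_{k+1})=w_{r_{k+1}}(t_{k+1})=w_{r_l}(t_l)=x_{r_l}(t_l).\]
Therefore $z(a)^{A'}$ decides $X(z)$.
\end{proof}

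We turn to ordinals. Call a set of ordinals \emph{compact} if it is countable, contains $0$, and contains the supremum of each of its subsets. Fix a non-principal ultrafilter $\mathsf U_0$ on $\omega$. For each ordinal $\alpha$ of countable cofinality that we use, fix an increasing cofinal sequence $\langle\alpha[k]\mid k<\omega\rangle$.

\begin{definition}
Let $C$ be compact and $\alpha:=\max C$.
\begin{enumerate}
\item For $\alpha>0$ we define an ultrafilter $\sP^C$ on $C\cap\alpha$. If $\cf(\alpha)=\omega$, it is the image of $\mathsf U_0$ under $k\mapsto\max(C\cap[0,\alpha[k]])$. Otherwise, it is principal at $\max(C\cap\alpha)$.
\item A \emph{chain of $C$} is a finite subset of $C$ that contains $0$ and $\alpha$. The ultrafilter $\Ch^C$ on the chains of $C$ is principal at $\{0\}$ if $\alpha=0$, and otherwise
\[\Ch^C:=\lim_{\zeta\to\sP^C}\{\alpha\}\cup\Ch^{C\cap[0,\zeta]}.\]
\item For compact $C^*\subseteq C$, put $\pi(\zeta):=\max(C^*\cap[0,\zeta])$. A chain $c$ is \emph{$C^*$-closed} if $\pi[c]\subseteq c$. In this case $c\cap C^*$ is a chain of $C^*$.
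\end{enumerate}
\end{definition}

\begin{lemma}\label{chains}
Let $C^*\subseteq C$, $\alpha$ and $\pi$ be as above.
\begin{enumerate}
\item Let $\alpha>0$. If $\alpha\in C^*$, then $\pi$ sends $\sP^C$ to $\sP^{C^*}$. Otherwise, $\sP^C$-most $\zeta$ satisfy $C^*\subseteq[0,\zeta]$.
\item $\Ch^C$-most chains are $C^*$-closed, and $c\mapsto c\cap C^*$ sends $\Ch^C$ to $\Ch^{C^*}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) is immediate. For (2) we use induction on $\alpha$. For each $\zeta\in C\cap\alpha$, most chains $c'$ of $C\cap[0,\zeta]$ satisfy $\pi[c']\subseteq c'$, and their traces on $C^*$ are distributed according to $\Ch^{C^*\cap[0,\pi(\zeta)]}$. If $\alpha\in C^*$, the claim follows from (1). Otherwise, for most $\zeta$ we have $\pi(\alpha)=\pi(\zeta)\in c'$ and $C^*\cap[0,\pi(\zeta)]=C^*$, so the claim follows as well.
\end{proof}

\section{A matrix of Laver forcings}\label{matrix}

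From now on, $V$ satisfies the hypotheses of Theorem~\ref{A}. Let $\Lambda$ be the ordinal product $\mu\lambda$, which has size $\mu$ and cofinality $\lambda$. We order $\Omega:=\kappa\times\Lambda$ coordinatewise. First coordinates are called \emph{columns} and second coordinates \emph{rows}. We identify a stem in $X_N$ with the function $b\mapsto u(b)$ on $N$. Two stems are \emph{compatible} if they agree on their common domain.

We begin with the preparation. The proof of (H3) is the usual way of sealing antichains (cf.~\cite{Es}).

\begin{lemma}\label{prep}
There is an extension $W$ of $V$ by a $\sigma$-closed $\aleph_2$-cc poset that contains a family $\Hc$ of stems on countable subsets of $\Omega$, and filters $g_a\subseteq\Aor$ for $a\in\Omega$, with the following properties.
\begin{enumerate}[label=\rm(H\arabic*)]
\item Every countable subset of $\Omega$ is the domain of a member of $\Hc$.
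\item $\Hc$ is closed under restrictions and finite changes, and any two members differ at only finitely many points of their common domain.
\item Any family of pairwise incompatible members of $\Hc$ is countable.
\item Each $g_a$ is $\Aor$-generic over $W_a:=V[\Hc][\langle g_b\mid b\ne a\rangle]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mathbb Q$ be the set of stems on countable subsets of $\Omega$, where $q'\le q$ if $\dom q\subseteq\dom q'$ and $q'\rs\dom q=^*q$. Force with the product of $\mathbb Q$ and the countable support power $\Aor^\Omega$. A decreasing sequence in $\mathbb Q$ becomes $\subseteq$-increasing after finite changes, so the product is $\sigma$-closed. It is $\aleph_2$-cc by CH and the $\Delta$-system lemma. Let $\Hc$ be the generic filter on $\mathbb Q$, and let the $g_a$ be the other generic filters. Only (H3) needs proof.

Suppose that $(q_0,r_0)$ forces that $\dot{\mathcal A}\subseteq\Hc$ is a maximal family of pairwise incompatible stems. For a finite partial function $\rho$, let $q^\rho$ be $q$ overwritten by $\rho$. Assume that $(q_n,r_n)$ and $\rho$ are given, with $\dom\rho\subseteq\dom q_n$. Some $(q',r_{n+1})\le(q_n,r_n)$ forces $w_n\in\dot{\mathcal A}$ for a stem $w_n$ that is compatible with $q_n^\rho$ and has $\dom w_n\subseteq\dom q'$. Then $w_n=^*q'\rs\dom w_n$. So a finite change of $q'$ gives $q_{n+1}\supseteq q_n$ with $q_{n+1}^\rho\supseteq w_n$.

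By bookkeeping, treat every $\rho$ whose domain is contained in that of $q:=\bigcup_nq_n$. Let $r$ be below all $r_n$. Then $(q,r)$ forces that each member of $\Hc$ is compatible with some $q^\rho$, hence with some $w_n$. So it forces $\dot{\mathcal A}=\{w_n\mid n<\omega\}$.
\end{proof}

We work in $W$, which has the same countable sequences of ordinals as $V$. By genericity, countably many members of $g_a$ have a lower bound in $g_a$.

A \emph{rectangle} is a set $I=C\times D\subseteq\Omega$ with $C$ and $D$ compact. Its \emph{corner} is $a=(\alpha,\beta):=(\max C,\max D)$. We use Section~\ref{zfc} with $N=I$ and this $a$. A \emph{stem on $I$} now means a member of $\Hc$ with domain $I$. There are countably many of them. A stem on a larger rectangle is restricted without mention when it is used for a smaller one.

For a segment $t$ on $I$, put
\[\ch(t):=\{\xi\mid\last(t)\in t(\xi,\beta)\}.\]
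If $t(0,\beta)$ has at least two elements and $m$ is the second largest one, put $\cut(t):=(p,\ch(t))$, where $p$ is the part of $t$ with times at most $m$.

We define three kinds of ultrafilters on segments. A \emph{gap} is what happens between two consecutive points of the top row, and an \emph{epoch} is what happens between two consecutive points at the corner. A \emph{run} is a sequence of epochs that stops at a time chosen by $g_a$. To produce an epoch, we perform a run with fewer columns and replace its last gap by one that uses all the columns. A chain records the columns whose runs were interrupted in this way, so that the lower rows can resume them.

\begin{definition}\label{main}
By recursion on the corner $a=(\alpha,\beta)$ of $I=C\times D$, we define the following for all stems $u$ on $I$ and all chains $c$ of $C$.
\begin{enumerate}[label=\rm(D\arabic*)]
\item \emph{Gaps.} If $\beta=0$, then $\sG^I_{u,c}$ is the image of $\mathsf U_0$ under $n\mapsto\{n\}\times c\times\{0\}$. Otherwise, it is the image of
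\[\lim_{\eta\to\sP^D}\sR^{C\times(D\cap[0,\eta])}_{u,c}\]
under $s\mapsto s\cup(\{\last(s)\}\times c\times\{\beta\})$.

\item \emph{Epochs.} If $\alpha=0$, then $\sE^I_{u,c}:=\sG^I_{u,c}$. Otherwise, put $c':=c\cap\alpha$, $\alpha':=\max c'$, $I':=(C\cap[0,\alpha'])\times D$, and
\[\sE^I_{u,c}:=\lim_{(p,d)\to\sK^{I'}_{u,c'}}p\cup\sG^I_{u\cup p,\,d\cup\{\alpha\}}.\]

\item \emph{The system of $I$} consists of the stems on $I$ and of $\sE^I_u:=\lim_{c\to\Ch^C}\sE^I_{u,c}$. We write $(u,c)$ for the start $(u,\sE^I_{u,c})$, and $\nu^I_{u,c}$ and $\nu^I_u$ for the measures.

\item For a Borel map $X\colon X_I\to\mathcal P(\omega)$, choose $A\in g_a$ such that $z(a)^A$ almost surely decides $X(z)$. Put $\inU{X}:=\{z\mid z(a)^A\subseteq^*X(z)\}$.

\item \emph{Runs.} A set $Y$ of segments is in $\sR^I_{u,c}$ iff
\[\nu^I_{u,c}\big(\inU{\{n\in z(a)\mid z^u_n\in Y\}}\big)=1.\]
Define $\sR^I_u$ likewise from $\nu^I_u$. Let $\sK^I_{u,c}$ be the image of $\sR^I_{u,c}$ under $\cut$.
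\end{enumerate}
\end{definition}

\begin{lemma}\label{shape}
The recursion is well defined. Moreover, the following hold for any compact $C^*\subseteq C$.
\begin{enumerate}
\item For gaps, epochs and runs, most $s$ are above a given $\varphi$ and have $\last(s)\in s(0,0)$.
\item For $\sG^I_{u,c}$-most $s$, the part of $s$ in row $\beta$ is $\{\last(s)\}\times c\times\{\beta\}$.
\item $\sE^I_{u,c}$ is regular. For most $s$, $\ch(s)$ is a chain of $C$, and it is $C^*$-closed if $c$ is.
\item\label{sel} Given countably many Borel maps $X_j\colon X_I\to\mathcal P(\omega)$ and $f_j\colon X_I\to\omega^\omega$, there is an $A\in g_a$ such that, almost surely, $z(a)^A$ decides each $X_j(z)$ and is $f_j(z)$-sparse for each $j$.
\item\label{intree} If $T$ is a tree at $(u,c)$, then $\sR^I_{u,c}$-most $t$ have the form $t_k$, with $k\ge1$, for a node of $T$. The same holds with $c$ omitted.
\item\label{cutchain} For $\sK^I_{u,c}$-most $(p,d)$, the set $d$ is a $C^*$-closed chain of $C$.
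\end{enumerate}
\end{lemma}
\begin{proof}
We argue along the recursion. Item (2), and item (1) for gaps and epochs, follow from the definitions and from (1) for smaller rectangles.

(3): This is (2) when $\alpha=0$. Otherwise, the segment $p$ in (D2) does not meet column $\alpha$, which gives regularity. Also $\ch(s)=d\cup\{\alpha\}$, where $\max d=\alpha'$ and $\pi[d]\subseteq d$ by (6) for $I'$. If $c$ is $C^*$-closed, then $\pi(\alpha)$ is either $\alpha$ or $\pi(\alpha')$, so $d\cup\{\alpha\}$ is $C^*$-closed.

(4): The system of $I$ is defined from $\Hc$ and the $g_b$ with $b<a$, by quantifying over countable objects. So it belongs to $W_a$, and its measures are the same there. For each stem and each of the given maps, Lemmas~\ref{sparse} and~\ref{unsplit} give a dense open subset of $\Aor$ in $W_a$. The filter $g_a$ meets these countably many sets, and we take a lower bound.

This justifies (D4). Since $g_a$ is a filter, $\inU X$ does not depend on $A$ modulo null sets, and it respects intersections and complements modulo null sets. If $z\in[T]$, then $z^u_n$ is one of the $t_k$, $k\ge1$, for all but finitely many $n\in z(a)$. Hence (D5) defines an ultrafilter, and (5) holds. Item (1) for runs follows from (5).

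(6): By (3) and Lemma~\ref{chains}, there is a tree in which $\ch(s_k)$ is a $C^*$-closed chain for all $k\ge1$. Now apply (5).
\end{proof}

\begin{lemma}\label{runs}
Fix a rectangle $I$. In {\rm(1)} and {\rm(2)}, any of the chains may be omitted.
\begin{enumerate}
\item\label{rread} Let $B_t$ be a Borel set for each segment $t$. Then $\nu_{u\cup t}(B_t)=1$ for $\sR_{u,c}$-most $t$ iff
\[\nu_{u,c}\big(\inU{\{n\in z(a)\mid z\in B_{z^u_n}\}}\big)=1.\]
\item\label{glue} Let $p_i$ be segments disjoint from $u$. Suppose that, for each Borel $B$, we have $\nu_{u,c}(B)=\nu_{u\cup p_i,c_i}(B)$ for $\sW$-most $i$. Then $\sR_{u,c}=\lim_{i\to\sW}p_i\cup\sR_{u\cup p_i,c_i}$. In particular, $\sR_{u,c}=\lim_{t\to\sE_{u,c}}t\cup\sR_{u\cup t}$.
\item\label{lastgap} $\sR_{u,c}=\lim_{(p,d)\to\sK_{u,c}}p\cup\sG_{u\cup p,d}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) follows from (D5) by reading. For (2), note that on a tree at $(u\cup p_i,c_i)$ we have $z^u_n=p_i\cup z_n^{u\cup p_i}$ for all large $n$.

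(3): Let $Y_{p,d}\in\sG_{u\cup p,d}$ be given for all $p$ and $d$. By (D2), an epoch ends with a gap, and the previous point of the top row is the last time before this gap. So there is a tree at $(u,c)$ in which each $t_k$, $k\ge1$, has the form $p\cup s$ with $(p,d)=\cut(t_k)$ and $s\in Y_{p,d}$. By Lemma~\ref{shape}\ref{intree}, $\sR_{u,c}$-most $t$ have this form. Hence the ultrafilter on the right is contained in $\sR_{u,c}$, and so they are equal.
\end{proof}

We can now prove that the systems cohere. For $J\subseteq I$, write $z\rs J:=z\cap(\omega\times J)$, and identify a subset of $X_J$ with its preimage in $X_I$. By Lemma~\ref{shape}(1), restriction does not change the last time of most segments.

\begin{theorem}\label{proj}
Let $J=C^*\times D^*\subseteq I=C\times D$ be rectangles with corners $a^*$ and $a=(\alpha,\beta)$. Let $u$ be a stem on $I$, let $c$ be a $C^*$-closed chain of $C$, and put $c^*:=c\cap C^*$.
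\begin{enumerate}
\item\label{pG} $\sG^I_{u,c}\rs J$ is $\sG^J_{u,c^*}$ if $\beta\in D^*$, and it is $\sR^J_{u,c^*}$ otherwise.
\item\label{pE} $\sE^I_{u,c}\rs J$ is $\sE^J_{u,c^*}$ if $a^*=a$, and it is $\sR^J_{u,c^*}$ otherwise.
\item\label{pnu} $\nu^I_{u,c}(B)=\nu^J_{u,c^*}(B)$ for each Borel $B\subseteq X_J$.
\item\label{pU} If $a^*\ne a$ and $A\in g_{a^*}$, then $z(a)\subseteq^*z(a^*)^A$ almost surely in $X_I$.
\item\label{pR} $\sR^I_{u,c}\rs J=\sR^J_{u,c^*}$.
\end{enumerate}
Items \ref{pE}, \ref{pnu} and \ref{pR} also hold with the chains omitted.
\end{theorem}
\begin{proof}
We use induction on $a$. In each item, the version without chains follows by taking the limit along $\Ch^C$ and using Lemma~\ref{chains}.

\ref{pG}: This is clear for $\beta=0$. For $\beta>0$, apply \ref{pR} to the rectangles $C\times(D\cap[0,\eta])$ in (D1), and apply Lemma~\ref{chains}(1) to $D^*\subseteq D$.

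\ref{pE}: For $\alpha=0$ this is \ref{pG}. Let $\alpha>0$, and let $c'$, $\alpha'$ and $I'$ be as in (D2). Put $J':=J\cap I'$. All limits below are taken along $(p,d)\to\sK^{I'}_{u,c'}$. By Lemma~\ref{shape}, both $d$ and $d\cup\{\alpha\}$ are closed under $\pi$ for most $(p,d)$. Write $p^*:=p\rs J$ and $d^*:=d\cap C^*$. We distinguish three cases.

\emph{Case 1: $\alpha\notin C^*$.} Since $\pi(\alpha)\in c'$, we have $J\subseteq I'$. By \ref{pG}, the ultrafilters $\sG^I_{u\cup p,d\cup\{\alpha\}}$ and $\sG^{I'}_{u\cup p,d}$ have the same restriction to $J$. So, by Lemma~\ref{runs}\ref{lastgap} and by \ref{pR} for $I'$,
\[\sE^I_{u,c}\rs J=\big(\lim p\cup\sG^{I'}_{u\cup p,d}\big)\rs J=\sR^{I'}_{u,c'}\rs J=\sR^J_{u,c^*}.\]

In the remaining cases $\alpha\in C^*$. Then $\max(c^*\cap\alpha)=\pi(\alpha')=\max d^*$. So $J'$ is the smaller rectangle that (D2) uses in $J$, both for the chain $c^*$ and for the chains $d^*\cup\{\alpha\}$.

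\emph{Case 2: $\alpha\in C^*$ and $\beta\in D^*$.} As $I'$ and $J'$ have the same top row, cutting commutes with restriction. So, by \ref{pR} for $I'$, the map $(p,d)\mapsto(p^*,d^*)$ sends $\sK^{I'}_{u,c'}$ to $\sK^{J'}_{u,c^*\cap\alpha}$. Together with \ref{pG}, this gives $\sE^I_{u,c}\rs J=\sE^J_{u,c^*}$.

\emph{Case 3: $\alpha\in C^*$ and $\beta\notin D^*$.} Restrict the identity of Lemma~\ref{runs}\ref{lastgap} for $I'$ to $J'$. By \ref{pR} and \ref{pG} for $I'$, we get
\[\sR^{J'}_{u,c^*\cap\alpha}=\lim p^*\cup\sR^{J'}_{u\cup p^*,d^*}.\]
Most runs $t$ in $\sR^{J'}_{u\cup p^*,d^*}$ come after $p^*$ and have at least two points in the top row of $J'$. For such $t$, if $\cut(t)=(q,d')$, then $\cut(p^*\cup t)=(p^*\cup q,d')$. Hence we may apply $\cut$ to both sides and substitute the result in (D2) for $J$. This yields
\[\sE^J_{u,c^*}=\lim p^*\cup\sE^J_{u\cup p^*,\,d^*\cup\{\alpha\}}.\]
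By Lemma~\ref{nu}\ref{harm}, for each Borel $B$ we have $\nu^J_{u,c^*}(B)=\nu^J_{u\cup p^*,d^*\cup\{\alpha\}}(B)$ for most $(p,d)$. So, by Lemma~\ref{runs}\ref{glue} and by \ref{pG},
\[\sR^J_{u,c^*}=\lim p^*\cup\sR^J_{u\cup p^*,\,d^*\cup\{\alpha\}}=\sE^I_{u,c}\rs J.\]

\ref{pnu}: Let $T^*$ be a tree at $(u,c^*)$ for $J$. Suppose that $t$ is empty, or that $t\rs J$ is the union of a node of $T^*$. By \ref{pE} and Lemma~\ref{shape}\ref{intree}, for most next epochs $s$ of $I$, the segment $(t\cup s)\rs J$ is the union of a longer node of $T^*$. So there is a tree $T$ at $(u,c)$ for $I$ with $z\rs J\in[T^*]$ for all $z\in[T]$. In particular, null subsets of $X_J$ are null in $X_I$.

\ref{pU}: By (D5), $\sR^J_v$-most $s$ satisfy $(v\cup s)(a^*)\in A$ and $\max(v\cup s)(a^*)=\last(s)$. By \ref{pE}, each stem on $I$ carries a tree in which every epoch has this property, where $v$ is the stem reached before that epoch. Along such a tree, $\last(s_k)\in z(a^*)^A$ for all $k$.

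\ref{pR}: For a Borel map $X$ on $X_J$, the sets $\inU X$ computed for $J$ and for $I$ agree almost surely. This is clear if $a^*=a$, and it follows from \ref{pU} otherwise. Moreover, $z(a)\subseteq^*z(a^*)$ almost surely. Now use (D5) and \ref{pnu}.
\end{proof}

In view of \ref{pnu}, we drop the superscript of $\nu$. The value $\nu_u(B)$ depends only on the restriction of $u$ to a rectangle on which $B$ is defined.

\begin{lemma}\label{unb}
Let $J=C\times D$ be a rectangle, and let $f\colon X_J\to\omega^\omega$ be Borel.
\begin{enumerate}
\item If $\max C<\xi<\kappa$, then $z(\xi,0)\not\le^*f(z)$ almost surely for $I:=(C\cup\{\xi\})\times D$.
\item If $\max D<\eta<\Lambda$, then $z(0,\eta)\not\le^*f(z)$ almost surely for $I:=C\times(D\cup\{\eta\})$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1): Let $v$ be a stem on $I$ and $j:=|v(\xi,0)|$. By Theorem~\ref{proj}\ref{pE}, $\sE^I_v\rs J=\sR^J_v$, and most epochs $s$ have $\last(s)\in s(\xi,0)$. Write $s=p\cup s'$ as in (D2). Then $p$ is the first component of $\cut(s\rs J)$, and $\last(p)<\min s(\xi,0)$. Along a tree for $J$, the second largest point of $z^v_n$ in the top row tends to infinity with $n$. So, by Lemma~\ref{runs}\ref{rread}, most $s$ satisfy
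\[\nu_{v\cup s}\big(f(z)(j)<\min s(\xi,0)\big)=1.\]
By reading, each stem carries a tree along which every epoch contributes a new $j$ such that the $j$-th element of $z(\xi,0)$ exceeds $f(z)(j)$.

(2): Let $j:=|v(0,\eta)|$. By Theorem~\ref{proj}\ref{pG}, $\sG^I_{v,d}\rs J=\sR^J_{v,d}$. So most gaps $s$ satisfy $s(0,\eta)=\{\last(s)\}$ and $\nu_{v\cup s}(f(z)(j)<\last(s))=1$. Every epoch ends with such a gap, and we conclude as before.
\end{proof}

\section{Preservation}\label{pres}

Fix successor ordinals $\alpha_0<\kappa$ and $\beta_0<\Lambda$, and put $a_0:=(\alpha_0,\beta_0)$. We show that a sequence of strings $\sigma_n\in2^n$, $n\in z(a_0)$, catches only countably many reals that come from columns below $\alpha_0$ and rows below $\beta_0$. These reals need not be defined on the same rectangle as the sequence, so we have to consider enlargements of that rectangle.

A rectangle is \emph{low} if it is contained in $\alpha_0\times\beta_0$. A \emph{low name} is a Borel map $x\colon X_L\to2^\omega$ where $L$ is low. We call $L$ its \emph{support}. An \emph{enlargement} of $C\times D$ is a rectangle $(C\cup C_0)\times(D\cup D_0)$ where $C_0\times D_0$ is low. For a countable set $\Yc$ of low names, ``$x\in\Yc$'' denotes the Borel set $\{z\mid\exists y\in\Yc\colon x(z)=y(z)\}$.

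\begin{definition}
Let $I=C\times D$ be a rectangle with $a_0\in I$, let $u$ be a stem on $I$, and let $c$ be a chain of $C$ with $\alpha_0\in c$.
\begin{enumerate}
\item A \emph{lift} of $(I,u,c)$ is a triple $(I^+,u^+,c^+)$, where $I^+=C^+\times D^+$ is an enlargement of $I$, $u^+$ is a stem on $I^+$ extending $u$, and $c^+$ is a $C$-closed chain of $C^+$ with $c^+\cap C=c$. It \emph{carries} a set of low names if $I^+$ contains their supports.
\item A \emph{guess} is a function $F$ that assigns a string $F(s,n)\in2^n$ to each segment $s$ on $I$ and each $n<\omega$. For a segment $s$ on $I^+$, let $\Esc_{F,\Yc}(x,s)$ be the Borel set of those $z$ for which
\[x\in\Yc\quad\text{or}\quad\forall n\in s(a_0)\colon\ x(z)\rs n\ne F(s\rs I,n).\]
\item Let $\sW$ be one of $\sG$, $\sE$, $\sR$. We say that $\sW^I_{u,c}$ is \emph{safe} if, for each guess $F$, there is a countable set $\Yc$ of low names such that, for each low name $x$ and each lift that carries $\Yc\cup\{x\}$,
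\[\nu_{u^+\cup s}\big(\Esc_{F,\Yc}(x,s)\big)=1\text{ for $\sW^{I^+}_{u^+,c^+}$-most }s.\]
\end{enumerate}
\end{definition}

Note that $I^+$ has the same corner as $I$. Also, $\Esc_{F,\Yc}(x,s)$ is defined on the low rectangle $I^+\cap(\alpha_0\times\beta_0)$. In this section, all chains attached to rectangles that contain $a_0$ are assumed to contain $\alpha_0$. By Lemmas~\ref{chains} and~\ref{shape}, this is true for most of the chains produced in (D2) and (D3).

\begin{lemma}\label{base}
If the top row of $I$ is $\beta_0$, then $\sG^I_{u,c}$ is safe.
\end{lemma}
\begin{proof}
Let $J:=C\times(D\cap\beta_0)$. Since $\beta_0$ is a successor, a gap is obtained from a run $s$ of $J$ by adding points of row $\beta_0$ at time $\last(s)$. The same holds in each lift. The only element of the gap at $a_0$ is $\last(s)$. So a guess $F$ amounts to a function $F'$ on the segments on $J$ with $F'(s)\in2^{\last(s)}$.

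Let $t$ be a segment on $J$. Let $v$ be a stem that extends $u\rs J\cup t$, on an enlargement $J^+$ of $J$ that contains the support of $x$. Say that $x$ \emph{passes $t$ at $v$} if
\[\nu_{v\cup s}\big(x(z)\supseteq F'(t\cup s\rs J)\big)=1\text{ for $\sR^{J^+}_v$-most }s.\]
By Theorem~\ref{proj}, this remains true when $v$ is extended to a further enlargement. If $x$ and $y$ both pass $t$ at $v$, then $\nu_v(x=y)=1$. Indeed, by Lemma~\ref{runs}\ref{rread}, the set of those $z$ for which $x(z)\rs n=y(z)\rs n$ for infinitely many $n$ has $\nu_v$-value $1$.

For each $t$, choose a maximal pairwise incompatible family $\mathcal A_t$ of stems at which some low name passes $t$. It is countable by (H3). For each $w\in\mathcal A_t$ choose such a name, taking its support to be $\dom w\cap(\alpha_0\times\beta_0)$. Let $\Yc$ be the countable set of all the chosen names.

Now fix $x$ and a lift that carries $\Yc\cup\{x\}$. Let $J^+$ be the part of $I^+$ below row $\beta_0$. By Lemma~\ref{runs}\ref{glue}, $\sR^{J^+}_{u^+,c^+}$ is a limit of ultrafilters $t^+\cup\sR^{J^+}_v$, where $v:=u^+\rs J^+\cup t^+$. Fix $t^+$ and put $t:=t^+\rs J$. If $x$ does not pass $t$ at $v$, then
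\[\nu_{v\cup s}\big(x(z)\not\supseteq F'(t\cup s\rs J)\big)=1\text{ for $\sR^{J^+}_v$-most }s.\]
If it passes, then $v$ is compatible with some $w\in\mathcal A_t$. As $\dom w\subseteq J^+$, the stem $v$ extends $w$. So some $y\in\Yc$ passes $t$ at $v$, and $\nu_v(x=y)=1$. By Lemma~\ref{runs}\ref{rread}, $\nu_{v\cup s}(x\in\Yc)=1$ for most $s$. In both cases we get the required conclusion.
\end{proof}

\begin{lemma}\label{future}
Assume that $\sE^I_{v,d}$ is safe for all $v$ and $d$. Let $\sigma_n\colon X_I\to2^n$ be Borel for $n<\omega$. Then there is a countable set $\Yc$ of low names such that, for each low name $x$ and each lift of any $(I,u,c)$ that carries $\Yc\cup\{x\}$,
\[\nu_{u^+,c^+}\big(x\in\Yc\text{ or }\forall n\in z(a_0)\smallsetminus u(a_0)\colon\ x(z)\rs n\ne\sigma_n(z)\big)=1.\]
\end{lemma}
\begin{proof}
For a stem $v$ on $I$, let $F_v(s,n)$ be the unique $\tau$ with $\nu_{v\cup s}(\sigma_n=\tau)=1$. Let $\Yc$ be the union, over all $v$ and $d$, of the sets given by the safety of $\sE^I_{v,d}$ for $F_v$.

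Given $x$ and a lift, there is a tree at $(u^+,c^+)$ in which each epoch $s$, played from a stem $v^+$, satisfies $\nu_{v^+\cup s}(\Esc_{F_v,\Yc}(x,s))=1$ for $v:=v^+\rs I$. For the epochs after the first, this uses that $\Ch^{C^+}$-most chains are $C$-closed and contain $\alpha_0$. By reading, we may assume that along each branch all these sets contain $z$, and that $\sigma_n(z)=F_v(s\rs I,n)$ for $n\le\last(s)$. This tree is as required.
\end{proof}

\begin{theorem}\label{allsafe}
For each rectangle $I$ containing $a_0$, all $\sG^I_{u,c}$, $\sE^I_{u,c}$ and $\sR^I_{u,c}$ are safe.
\end{theorem}
\begin{proof}
We use induction on the corner $a=(\alpha,\beta)$. Fix a guess $F$ in each part.

\emph{Gaps.} The case $\beta=\beta_0$ is Lemma~\ref{base}. If $\beta>\beta_0$, then $\sP^D$ concentrates on rows $\eta\ge\beta_0$, and it is the same in every lift. For each such $\eta$, apply the safety of $\sR^{C\times(D\cap[0,\eta])}_{u,c}$ to the guess
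\[(s,n)\mapsto F\big(s\cup(\{\last(s)\}\times c\times\{\beta\}),n\big).\]
The union of the resulting sets $\Yc$ works.

\emph{Epochs.} Write an epoch as $p\cup s$, as in (D2). For each $p$ and $d$, apply the safety of $\sG^I_{u\cup p,d\cup\{\alpha\}}$ to the guess $(s,n)\mapsto F(p\cup s,n)$. This gives a countable set of low names that takes care of all $n\in s(a_0)$. If $\alpha=\alpha_0$, then $p(a_0)=\emptyset$ and we are done.

Let $\alpha>\alpha_0$. Then $a_0\in I'$, and it remains to deal with $n\in p(a_0)$. Let $F_0(p,d,n)$ be the value of $F(p\cup s,n)$ for $\sG^I_{u\cup p,d\cup\{\alpha\}}$-most $s$. Apply the safety of $\sR^{I'}_{u,c'}$ to the guess $(t,n)\mapsto F_0(\cut(t),n)$ to get $\Yc_0$.

Fix $x$ and a lift that carries $x$ and all the names chosen so far. For $(I^+,u^+,c^+)$, the smaller rectangle in (D2) is an enlargement $I'^+$ of $I'$. Let $B_{p,d}$ be the set of those $z$ for which $x\in\Yc_0$, or $x(z)\rs n\ne F_0(p\rs I,d\cap C,n)$ for all $n\in p(a_0)$. By the choice of $\Yc_0$ and Lemma~\ref{runs}\ref{lastgap}, for $\sK^{I'^+}_{u^+,c^+\cap\alpha}$-most $(p,d)$ we have
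\[\nu_{u^+\cup p\cup s}(B_{p,d})=1\text{ for $\sG^{I'^+}_{u^+\cup p,d}$-most }s.\]
This value depends only on the restriction of $s$ to $L:=I^+\cap(\alpha_0\times\beta_0)$. By Theorem~\ref{proj}\ref{pG}, for most $(p,d)$ the ultrafilters $\sG^{I'^+}_{u^+\cup p,d}$ and $\sG^{I^+}_{u^+\cup p,d\cup\{\alpha\}}$ have the same restriction to $L$. So the display also holds for the second one. By the same theorem, most $s$ in the second one satisfy
\[F((p\cup s)\rs I,n)=F_0(p\rs I,d\cap C,n)\text{ for all }n\in p(a_0).\]
This proves that $\sE^I_{u,c}$ is safe.

\emph{Runs.} We use Lemma~\ref{shape}\ref{sel} twice. The functions below are defined on $[T]$ for a suitable tree $T$ at $(u,c)$, and they get a default value elsewhere. First, choose $A\in g_a$ such that $z(a)^A$ decides all the sets $\{m\mid F(z^u_m,n)=\tau\}$. This gives Borel maps $\sigma^0_n\colon X_I\to2^n$ and $f\colon X_I\to\omega^\omega$ such that
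\[F(z^u_m,n)=\sigma^0_n(z)\text{ whenever $n\le k$, $m\in z(a)^A$ and }m>f(z)(k).\]
Second, choose $A'\le A$ in $g_a$ such that $z(a)^{A'}$ is $f(z)$-sparse. By deleting finitely many points of $z(a)^{A'}$, we get a set $M(z)\subseteq z(a)^A\smallsetminus u(a)$, Borel in $z$, such that $f(z)(k)<m$ for all $k<m$ in $M(z)$. Let $\sigma^1_n(z):=F(z^u_m,n)$, where $m$ is the least element of $M(z)$ with $m\ge n$. Then
\[F(z^u_m,n)\in\{\sigma^0_n(z),\sigma^1_n(z)\}\text{ for all $m\in M(z)$ and }n\le m.\]
Indeed, the first value is taken if $M(z)$ meets $[n,m)$, and the second one is taken otherwise.

Apply Lemma~\ref{future} to $\sigma^0$ and to $\sigma^1$, and let $\Yc$ be the union of the two sets obtained. For $x$ and a lift that carries $\Yc\cup\{x\}$, the following set has $\nu_{u^+,c^+}$-value $1$:
\[\{z\mid z\in\Esc_{F,\Yc}(x,z^{u^+}_m)\text{ for all but finitely many }m\in z(a)^{A'}\}.\]
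By Lemma~\ref{runs}\ref{rread}, $\sR^I_{u,c}$ is safe.
\end{proof}

\begin{corollary}\label{count}
Let $a_0\in I$, and let $\sigma_n\colon X_I\to2^n$ be Borel for $n<\omega$. Then there is a countable set $\Yc$ of low names with the following property. If $x$ is a low name and $I^+$ is an enlargement of $I$ that contains the supports of $\Yc\cup\{x\}$, then almost surely in $X_{I^+}$, either $x\in\Yc$, or $x(z)\supseteq\sigma_n(z)$ for only finitely many $n\in z(a_0)$.
\end{corollary}
\begin{proof}
Combine Theorem~\ref{allsafe} and Lemma~\ref{future}, and take the limit along $\Ch^{C^+}$.
\end{proof}

\section{Consistency results}\label{cons}

We continue to work in $W$. For a rectangle $I$, let $\Bor_I$ be the algebra of Borel subsets of $X_I$ modulo the null sets. It is $\sigma$-complete by Lemma~\ref{nu}. It is $\sigma$-centered, because each non-zero element has $\nu_u$-value $1$ for one of the countably many stems $u$ on $I$. By CH, it has size $\aleph_1$.

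Let $J\subseteq I$. By (H1) and (H2), each stem on $J$ extends to a stem on $I$. So, by Theorem~\ref{proj}\ref{pnu}, taking preimages is an injective $\sigma$-homomorphism from $\Bor_J$ to $\Bor_I$, hence a complete embedding. These embeddings commute, and any countably many rectangles are contained in a single one. Let
\[\Bor:=\bigcup_I\Bor_I\]
be the direct limit.

\begin{lemma}\label{ccc}
$\Bor$ is a complete ccc Boolean algebra of size at most $\mu$.
\end{lemma}
\begin{proof}
Let $B_i\in\Bor_{I_i}$ be non-zero for $i<\omega_1$, and choose stems $u_i$ on $I_i$ with $\nu_{u_i}(B_i)=1$. By (H3), $u_i$ and $u_j$ are compatible for some $i\ne j$. By (H1) and (H2), they have a common extension $u$ to a rectangle containing $I_i\cup I_j$. Then $\nu_u(B_i\cap B_j)=1$. So $\Bor$ is ccc. It is $\sigma$-complete, hence complete. There are at most $\mu^{\aleph_0}=\mu$ rectangles, which gives the bound on the size.
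\end{proof}

\begin{proof}[Proof of Theorems~\ref{A} and~\ref{B}]
Let $G$ be $\Bor$-generic over $W$. By Lemmas~\ref{prep} and~\ref{ccc}, cofinalities are preserved and $\cfrak\le\mu$ in $W[G]$. The filter $G$ determines a set $z\subseteq\omega\times\Omega$ such that $z\rs I$ lies in a Borel set coded in $W$ iff the class of that set is in $G$. Put $e_a:=z(a)$ for $a\in\Omega$. These sets are infinite.

By the ccc, each real of $W[G]$ has the form $f(z\rs I)$ for some rectangle $I$ and some Borel map $f$ in $W$. We then say that the real \emph{appears in $I$}. Suppose that $I$ has corner $a=(\alpha,\beta)$. We have the following facts.
\begin{enumerate}[label=\rm(\alph*)]
\item If $b>a$, then $e_b\subseteq^*e_a$. Moreover, $e_b$ decides every subset of $\omega$ that appears in $I$, and it is $f$-sparse for every $f$ that appears in $I$. This follows from Lemma~\ref{shape}\ref{sel} and Theorem~\ref{proj}\ref{pU}. In particular, $e_b$ dominates all functions that appear in $I$.
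\item If $\xi>\alpha$ and $\eta>\beta$, then neither $e_{\xi,0}$ nor $e_{0,\eta}$ is dominated by a function that appears in $I$. The first claim needs only $\xi>\alpha$ and the second only $\eta>\beta$. This is Lemma~\ref{unb}.
\end{enumerate}

For $f\in\omega^\omega$, choose a rectangle in which it appears, and let $a(f)$ be its corner. By (a), $a(f)<b$ implies $f\le^*e_b$. By (b), $\max(e_{\xi,0},e_{0,\eta})\le^*f$ implies $(\xi,\eta)\le a(f)$. So $\langle\omega^\omega,\le^*\rangle$ is Tukey equivalent to $\Omega$, hence to $\kappa\times\lambda$. Therefore $\bfrak=\kappa$ and $\dfrak=\lambda$. By (b), the sets $e_{0,\eta}$ with $\eta<\Lambda$ are pairwise distinct, so $\cfrak=\mu$.

By (a), the sets $e_a$ generate an ultrafilter, modulo finite sets. It is a P-point because $\Omega$ is $\sigma$-directed, and it has an $f$-sparse member for each $f$. So it is selective. A cofinal copy of $\kappa\times\lambda$ in $\Omega$ gives the base required in Theorem~\ref{B}.

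It remains to prove BC. Suppose that some $X\subseteq2^\omega$ of size $\aleph_1$ has strong measure zero. Since $\Bor$ is ccc and $\kappa,\lambda\ge\aleph_2$ are regular, there are successor ordinals $\alpha_0<\kappa$ and $\beta_0<\Lambda$ such that each member of $X$ is the value at $z$ of a low name for $a_0=(\alpha_0,\beta_0)$. Choose $\sigma_n\in2^n$, for $n\in e_{a_0}$, such that each member of $X$ extends infinitely many of them. This sequence is given by Borel maps on some rectangle $I$ with $a_0\in I$. Let $\Yc$ be as in Corollary~\ref{count}. Then
\[X\subseteq\{y(z)\mid y\in\Yc\},\]
so $X$ is countable, a contradiction.
\end{proof}

\begin{corollary}
In the model of Theorem~\ref{A}, $\NA=\MA=\SN=[2^\omega]^{\le\aleph_0}$. In particular, it is consistent that, for each $\mathcal I\in\{\NA,\MA,\SN\}$,
\[\aleph_1=\cov(\mathcal M)=\non(\mathcal I)<\bfrak<\dfrak<\cov(\mathcal I)=\cfrak.\]
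\end{corollary}
\begin{proof}
Take $\kappa<\lambda<\mu$, and recall that $\cov(\mathcal M)\le\non(\SN)$ (see~\cite{BJ}).
\end{proof}

\section{Open problems}

Our construction realizes products of two chains as cofinal types of $\langle\omega^\omega,\le^*\rangle$, so it only gives regular values of $\dfrak$.

\begin{problem}
Is BC consistent with $\dfrak$ singular?
\end{problem}

More generally, one may ask for a full version of Hechler's theorem.

\begin{problem}
Let $Q$ be a partial order in which every subset of size $\aleph_1$ has a strict upper bound. Is there a cardinal preserving extension where BC holds and $Q$ embeds cofinally into $\langle\omega^\omega,\le^*\rangle$?
\end{problem}

Definition~\ref{main} is a recursion on corners, and it uses that each rectangle has one. We do not know how to carry it out when $Q$ has infinite antichains that must be respected.

Finally, the model of~\cite{GKSW} suggests the following question.

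\begin{problem}
Are BC and the dual Borel conjecture together consistent with $\bfrak<\dfrak$?
\end{problem}

\end{document}
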